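\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\title[Finite energy blowup profiles for rough solutions]
{Finite energy blowup profiles for the $L^2$-critical focusing nonlinear Schr\"odinger equation with rough data of arbitrary mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
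We show that every finite time blowup solution of the focusing mass-critical NLS with data in $L^2(\R^d)$, $d\ge1$, has a limiting profile in $H^1$, modulo scaling, translations and Galilean boosts. The profile has zero energy, carries at least the mass of the ground state, and lives at a scale $o((T^*-t)^{1/2})$. We also obtain an $H^1$ profile without boosts for data in $H^s$, for all $s>0$ when $d\le2$ and for $s>s_1(d)$ when $d\ge3$, where $s_1(d)<\frac12$. Visan and Zhang proved this for $s>s_0(d)>0.9$, with scale $O((T^*-t)^{s/2})$. Finally, for $d\ge4$ the mass of the ground state concentrates along every sequence of times.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the formation of singularities for the Cauchy problem
\begin{equation}\label{nls}
\begin{cases}
iu_t+\Delta u=-|u|^{\frac4d}u,\\
u(0)=u_0\in H^s(\R^d),\quad s\ge0,
\end{cases}
\end{equation}
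in dimensions $d\ge1$. Throughout, $p:=\frac4d$ and $q:=2+p$.

The problem is locally wellposed for all $s\ge0$; see \cite{caz}. The flow preserves the mass $M(u):=\|u\|_2^2$ and, when $s\ge1$, the energy and the momentum
$$
E(u):=\tfrac12\|\nabla u\|_2^2-\tfrac1q\|u\|_q^q,\qquad \cP(u):=\Im\int\bar u\nabla u\,dx.
$$
The equation is invariant under phase rotations, Galilean boosts, scaling and translations. On initial data these act through the group $\cG$ of unitary maps
$$
(gf)(x)=e^{i\theta}e^{ix\cdot\xi}\rho^{\frac d2}f(\rho x+y).
$$
We call $\rho$ the \emph{scale} of $g$. If the maximal forward time of existence $T^*$ is finite, then $S_{[0,T^*)}(u)=\infty$, where $S_I(u):=\int_I\int|u|^q\,dx\,dt$.

Let $Q$ be the ground state, that is, the positive radial $H^1$ solution of $\Delta Q-Q+Q^{1+p}=0$. By Weinstein's sharp Gagliardo--Nirenberg inequality \cite{wein},
\begin{equation}\label{gn}
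f\in H^1\setminus\{0\},\quad E(f)\le0\qquad\Longrightarrow\qquad\|f\|_2\ge\|Q\|_2.
\end{equation}
For $H^1$ data the conserved energy is negligible at the scale of the singularity. Because of this, blowup solutions concentrate the mass of $Q$ (Merle and Tsutsumi \cite{mt}), and after rescaling they have weak limits $V\in H^1$ with $\|V\|_2\ge\|Q\|_2$ (Nawa \cite{nawa}, Hmidi and Keraani \cite{hk1}).

The $I$-method carries this argument a little below $H^1$. This was done for $d=2$ and $s>\frac{1+\sqrt{11}}5$ by Colliander, Raynor, Sulem and Wright \cite{crsw} and by Hmidi and Keraani \cite{hk2}, and for $d=1$ and $s>\frac{10}{11}$ by Tzirakis \cite{tz}. For $d\ge3$, Visan and Zhang \cite{vz} proved that
$$
\rho_n^{\frac d2}u(t_n,\rho_n\cdot+x_n)\rightharpoonup V\in H^1,\qquad\|V\|_2\ge\|Q\|_2,\qquad\rho_n\lesssim(T^*-t_n)^{\frac s2},
$$
along some sequence $t_n\nearrow T^*$, provided $s>s_0(d)$. Their exponent $s_0(d)$ exceeds $0.9$ and tends to $1$ as $d\to\infty$.

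For $L^2$ data, concentration of a small amount of mass was proved by Bourgain \cite{bou}, Keraani \cite{ker}, and B\'egout and Vargas \cite{bv}. The scattering theorems of Killip, Tao, Visan and Zhang \cite{ktv,kvz} and of Dodson \cite{dod-foc} raise this amount to $M(Q)$, along a sequence of times. Recently Kwak and Kwon \cite{kk} showed that windows of width $o((T^*-t)^{1/2})$ suffice. These concentration results do not provide a profile of finite energy. Such profiles are available near the ground state: if $M(u)$ is close to $M(Q)$, then $Q$ itself is a weak limit modulo $\cG$, by work of Fan \cite{fan} for radial data and of Dodson \cite{dod-seq} in general. See also \cite{cr,mmsz} for rough perturbations of log-log solutions, and \cite{ktv,kvz} for the regularity of radial almost periodic solutions.

Our first result needs no regularity, no symmetry and no bound on the mass.

\begin{theorem}\label{T1}
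Let $d\ge1$ and $u_0\in L^2(\R^d)$, and suppose that the solution $u$ of \eqref{nls} blows up at time $0<T^*<\infty$. Then there are $V\in H^1(\R^d)$, times $t_n\nearrow T^*$, scales $\rho_n=o((T^*-t_n)^{1/2})$ and $x_n,\xi_n\in\R^d$ such that
\begin{equation}\label{conv}
e^{ix\cdot\xi_n}\rho_n^{\frac d2}u(t_n,\rho_nx+x_n)\to V(x)
\end{equation}
weakly in $L^2$ and strongly in $L^2_{loc}$. Moreover,
$$
\|V\|_2\ge\|Q\|_2,\qquad E(V)=0,\qquad\cP(V)=0.
$$
The solution with initial datum $V$ exists for all $t\in\R$, is bounded in $H^1$, and has an orbit that is precompact in $L^2$ modulo scaling and translations.
\end{theorem}

The power $\frac12$ cannot be increased in general, because of the log-log solutions \cite{mr}. Nor can one always take $V=Q$, because of the pseudoconformal transforms of excited states. Theorem~\ref{bubble} below is a version for sequences of solutions, which also covers failure of scattering in infinite time.

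The boosts $\xi_n$ are customary in the $L^2$ theory, but they do not appear in \cite{crsw,hk2,tz,vz}. They can be dispensed with above the exponent
$$
s_1(d):=\begin{cases}0,&d=1,2,\\[2pt] \frac37,&d=3,\\[2pt] \frac{d+2}{2(d+3)},&d\ge4.\end{cases}
$$

\begin{theorem}\label{T2}
Let $d\ge1$, $s>s_1(d)$ and $u_0\in H^s(\R^d)$, and suppose that $u$ blows up at time $0<T^*<\infty$. Then there are $V\in H^1(\R^d)$ with $\|V\|_2\ge\|Q\|_2$, times $t_n\nearrow T^*$, scales $\rho_n=o((T^*-t_n)^{1/2})$ and $x_n\in\R^d$ such that
$$
\rho_n^{\frac d2}u(t_n,\rho_n\cdot+x_n)\to V\quad\text{weakly in $L^2$ and strongly in $L^2_{loc}$.}
$$
\end{theorem}

This contains the main theorem of \cite{vz}. It applies to $H^{1/2}$ data in every dimension, and to the whole subcritical range when $d\le2$.

The results above choose the sequence of times. In high dimensions, mass concentration holds along all sequences. (Compare \cite{ker}, where arbitrary sequences are treated below twice the minimal blowup mass.)

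\begin{theorem}\label{T3}
Let $d\ge4$ and let $u$ be as in Theorem~\ref{T1}. Every sequence $t_n\nearrow T^*$ has a subsequence along which \eqref{conv} holds weakly in $L^2$, for some $x_n$, $\xi_n$, $\rho_n\lesssim(T^*-t_n)^{1/2}$ and some $V\in L^2$ with $\|V\|_2\ge\|Q\|_2$. Consequently, if $\alpha(t)(T^*-t)^{-1/2}\to\infty$, then
$$
\liminf_{t\nearrow T^*}\ \sup_{y\in\R^d}\int_{|x-y|\le\alpha(t)}|u(t,x)|^2\,dx\ge M(Q).
$$
\end{theorem}

We expect that the profile in Theorem~\ref{T1} can be taken to be a standing wave, and that boosts are not needed for $0\le s\le s_1(d)$ either. We prove neither statement.

To prove Theorem~\ref{T1} we minimize the mass among all nonscattering limits of $u$, in the spirit of \cite{dkm,fan,tvz}. This produces almost periodic solutions. We analyze them by Dodson's scheme \cite{dod-def,dod-foc,dod-seq}, which combines a long-time Strichartz estimate with a frequency-truncated interaction Morawetz identity at a slowly varying scale. We need the long-time estimate at arbitrary mass, and we give a proof in all dimensions based on finite differences and the transport of mass.

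Theorem~\ref{T2} does not use almost periodicity. Instead of summing energy increments over intervals of local existence, we show that high frequency waves interact weakly with $u$ over the whole time interval at once. For $d\ge3$ we then smooth $u$ in time, not in space. The use of time derivatives for rough nonlinearities goes back to Kato \cite{kato} (see also \cite{invsq}), and the commutator is treated as in \cite{cet}. Theorem~\ref{T3} uses the integrable dispersive decay available in high dimensions, as in \cite{tao}.

Section~2 contains notation and basic lemmas, and Section~3 the local theory and the compactness arguments. Section~4 proves the long-time estimates. Sections~5 and~6 control the energy in the settings of Theorems~\ref{T1} and~\ref{T2}. The three theorems are proved in Sections~7--9.

\section{Preliminaries}

We write $\|\cdot\|_{a,b}$ for the norm of $L^a_tL^b_x$ on the time interval under discussion, and $\tau_hf:=f(\cdot-h)$. Implicit constants may depend on $d$ and on an upper bound for the mass. The Fourier transform is unitary, with $\widehat{\nabla f}=i\eta\hat f$, and the \emph{spectrum} of a function is the support of its spatial Fourier transform. Fix a smooth radial $0\le\varphi\le1$ with $\varphi=1$ for $|\eta|\le1$ and $\varphi=0$ for $|\eta|\ge2$. For $K>0$, let $P_{\le K}$ have symbol $\varphi(\eta/K)$, and let $P_{>K}:=1-P_{\le K}$. We also fix a real Schwartz function $\psi$ on $\R$ with spectrum in $[-\frac12,\frac12]$ and $\psi\ge1$ on $[-1,1]$, and a bounded primitive $\Phi$ of $\psi^2$.

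Let $F(z):=-|z|^pz$ and $\beta:=\min\{1,p\}$. Then
\begin{gather}
|F(z+h)-F(z)|\lesssim(|z|^p+|h|^p)|h|,\label{F1}\\
|F(z+h)-F(z)-F'(z)h|\lesssim|h|^{1+\beta}(|z|+|h|)^{p-\beta},\label{F2}
\end{gather}
where $F'$ is the real derivative.

For $d\ge3$ let $X:=L^2_tL_x^{2d/(d-2)}$ and $X':=L^2_tL_x^{2d/(d+2)}$. Let $\cS:=L^\infty_tL^2_x\cap L^q_{t,x}$, intersected with $X$ if $d\ge3$. The Strichartz estimates \cite{kt} bound $\|w\|_\cS$ by $\|w(t_0)\|_2$ plus the norm of $(i\partial_t+\Delta)w$ in $L^{q'}_{t,x}$, or in $X'$ if $d\ge3$. We also need the estimate behind the endpoint case.

\begin{lemma}[{\cite[Lemma 4.1]{kt}}]\label{KT}
Let $d\ge3$ and $\vartheta(a):=\frac d2(\frac12-\frac1a)-\frac12$. If $J,J'$ are intervals of length $2^k$ at distance $\sim2^k$, and $a,b$ are close to $\frac{2d}{d-2}$, then
$$
\Bigl|\int_J\int_{J'}\langle e^{i(t-t')\Delta}G(t'),H(t)\rangle\,dt'\,dt\Bigr|\lesssim2^{-k(\vartheta(a)+\vartheta(b))}\|G\|_{2,a'}\|H\|_{2,b'}.
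$$
\end{lemma}

We measure regularity by differences taken around a moving frequency. Given a solution $v$ and a continuous function $\xi(t)$, set $W:=|v|^p$ and
\begin{gather*}
\delta_hf:=e^{ih\cdot\xi(t)}\tau_hf-f,\qquad\omega_K(h):=K^d\langle Kh\rangle^{-d-3},\\
\Omega_K[f]:=\Bigl(\int\omega_K(h)|\delta_hf|^2\,dh\Bigr)^{\frac12},\qquad\Omega_K:=\Omega_K[v],\\
\nu_K(I):=\int_I\int\bigl(W\Omega_K^2+\Omega_K^q\bigr)\,dx\,dt.
\end{gather*}
Minkowski's inequality gives $\|\Omega_K[f]\|_q\lesssim\|f\|_q$, so $\nu_K(I)\lesssim S_I(v)$. The measure $\nu_K$ is unchanged by a Galilean transformation if $\xi(t)$ is shifted accordingly.

\begin{lemma}\label{pointwise}
Suppose that $|\xi(t)|\le K$, and let $z:=P_{\le K}v$. At time $t$, for $|h|\le K^{-1}$ and $K'\ge K$,
\begin{gather}
\omega_K*\Omega_K^2\lesssim\Omega_K^2,\label{p1}\\
|v-z|\lesssim\Omega_K,\qquad|\delta_hz|\lesssim K|h|\Omega_K,\qquad|(\nabla-i\xi(t))z|\lesssim K\Omega_K,\label{p2}\\
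\Omega_{K'}[z]\lesssim\tfrac K{K'}\Omega_K,\label{p3}\\
\int|P_{>K}F(v)|\,|f|\lesssim\Bigl(\int W\Omega_K^2\Bigr)^{\frac12}\Bigl(\int W\bigl(|f|^2+\omega_K*|f|^2\bigr)\Bigr)^{\frac12}.\label{p4}
\end{gather}
\end{lemma}

\begin{proof}
The bound \eqref{p1} follows from $|\delta_hv(x-y)|\le|\delta_{h+y}v(x)|+|\delta_yv(x)|$ and $\omega_K*\omega_K\lesssim\omega_K$.

Write the kernel of $P_{\le K}$ as $e^{ih\cdot\xi(t)}k(h)$. Then $\int k=1$ and $|k|+K^{-1}|\nabla k|\lesssim\omega_K$, and
$$
P_{>K}f=-\int k(y)\delta_yf\,dy,\qquad\delta_hz=\int\bigl(k(y-h)-k(y)\bigr)\delta_yv\,dy.
$$
Cauchy--Schwarz gives the first two bounds in \eqref{p2}, and letting $h\to0$ gives the third.

In \eqref{p3}, the region $|h|\le K^{-1}$ is handled by \eqref{p2}. Elsewhere $\omega_{K'}\lesssim(K/K')^3\omega_K$, and $\Omega_K[z]\le\Omega_K+\Omega_K[v-z]\lesssim\Omega_K$ by \eqref{p1} and \eqref{p2}.

Finally, $|P_{>K}F(v)|\lesssim\int\omega_K(h)(W+\tau_hW)|\delta_hv|\,dh$ by \eqref{F1}. We obtain \eqref{p4} from Cauchy--Schwarz in $(x,h)$ and the identity $|\delta_hv(x+h)|=|\delta_{-h}v(x)|$.
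\end{proof}

\begin{lemma}[Exchange of mass between frequencies]\label{flux}
Let $a$ be real and bounded, with spectrum in $|\eta|\le K$, and let $w:=P_{>K}v$. Then
\begin{equation}\label{fluxid}
\Im\int a\,\overline{P_{\le4K}v}\,P_{\le4K}F(v)=-\Im\int\bar f\,P_{>K}F(v),
\end{equation}
where $f:=P_{\le4K}(aP_{>4K}w)+P_{>4K}(aw)$. If $|\xi(t)|\le K$, this quantity is $O(\|a\|_\infty\int W\Omega_K^2)$.
\end{lemma}

\begin{proof}
Since $\bar vF(v)$ is real, the left side equals
$$
-\Im\int a\bigl(\overline{P_{>4K}v}\,P_{\le4K}F(v)+\bar v\,P_{>4K}F(v)\bigr).
$$
Only frequencies $|\eta|\ge3K$ of $v$ and $F(v)$ contribute, so we may apply $P_{>K}$ to both. This gives \eqref{fluxid}. By \eqref{p1} and \eqref{p2}, $|f|\lesssim\|a\|_\infty\Omega_K$. Now use \eqref{p4} and \eqref{p1}.
\end{proof}

The last lemma of this section is a special case of the compactness theorem of Hmidi and Keraani.

\begin{lemma}[\cite{hk1}]\label{HK}
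Let $f_n$ be bounded in $H^1$, with $\|\nabla f_n\|_2=1$ and $\limsup E(f_n)\le0$. Then there are $x_n\in\R^d$ such that a subsequence of $f_n(\cdot+x_n)$ converges weakly in $H^1$ to some $V$ with $\|V\|_2\ge\|Q\|_2$.
\end{lemma}

\section{Local $L^2_x$ theory and compactness}

Solutions belong to $C_tL^2_x\cap L^q_{t,x}$ on compact time intervals. We use the following standard facts; see \cite{caz,kv,tvz}. If $S_I(u)$ is bounded, then so is $\|u\|_\cS$, regularity $H^s$ with $s\le1$ persists on $I$, and $u$ depends on its data in a Lipschitz way in $\cS$. If the free evolution of $u(t_0)$ is small in $L^q_{t,x}$ on an interval containing $t_0$, then $u$ exists and is small there. By Bernstein's inequality, there is therefore $0<\eta_0<\frac12\|Q\|_2$ such that for $\eta\le\eta_0$,
\begin{equation}\label{lwp}
\|P_{>L}u(t_0)\|_2\le\eta\quad\Longrightarrow\quad\|u\|_{q,q}\lesssim\eta\ \text{ on }|t-t_0|\le c(\eta,M(u))L^{-2}.
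\end{equation}
By local smoothing and the Aubin--Lions lemma, solutions with bounded mass and bounded $S_I$ form a precompact subset of $L^2_{loc}(I\times\R^d)$.

We use the following theorem of Kwak and Kwon.

\begin{theorem}[{\cite[Theorem 1.1]{kk}}]\label{KK}
If an $L^2$ solution $u$ blows up at time $T<\infty$, then for every $\eps>0$,
$$
\limsup_{t\nearrow T}\ \sup_{y}\int_{y+[-\eps\sqrt{T-t},\,\eps\sqrt{T-t}]^d}|u(t,x)|^2\,dx\ge M(Q).
$$
\end{theorem}

A \emph{copy} of a solution is its image under a time translation and the spacetime symmetry induced by an element of $\cG$.

\begin{definition}
Let $u_n$ be solutions on intervals $I_n$, with bounded mass. A solution $v$ on an open interval $I$ is a limit of $(u_n)$ if, along a subsequence, there are copies $\tilde u_n$ of $u_n|_{I_n}$ whose time intervals eventually contain each compact subset of $I$, and $\tilde u_n\to v$ in $L^2_{loc}(I\times\R^d)$.
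\end{definition}

In this case $M(v)\le\limsup M(u_n)$. By a diagonal argument, a limit of a sequence of limits of $(u_n)$ is again a limit of $(u_n)$.

The next statement combines the linear and nonlinear profile decompositions \cite{bv,ker,tvz}. For this formulation see \cite[Section 2]{fan} and \cite[Proposition 3.3]{kk}.

\begin{proposition}\label{profile}
Let $f_n$ be bounded in $L^2$. Along a subsequence, there are $\phi^j\in L^2$, elements $g_n^j\in\cG$ of scale $\rho^j_n$, and times $s_n^j$ with $s_n^j\equiv0$ or $s_n^j\to\pm\infty$, such that $e^{-is_n^j\Delta}g_n^jf_n\rightharpoonup\phi^j$, $\sum_jM(\phi^j)\le\limsup M(f_n)$, and
$$
\lim_{J\to\infty}\limsup_{n\to\infty}\Bigl\|e^{it\Delta}\Bigl(f_n-\sum_{j\le J}(g_n^j)^{-1}e^{is_n^j\Delta}\phi^j\Bigr)\Bigr\|_{q,q}=0.
$$
Let $u_n$ be the maximal solution with datum $f_n$, and $u_n^j$ its copy with $u_n^j(s_n^j)=g_n^jf_n$. Let $v^j$ be the maximal solution with $\|v^j(s_n^j)-e^{is_n^j\Delta}\phi^j\|_2\to0$, and $T^j$ its final time. Suppose that $t_n\ge0$ and
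$$
\limsup_n\bigl(s_n^j+(\rho_n^j)^{-2}t_n\bigr)<T^j\quad\text{whenever $v^j$ does not scatter forward.}
$$
Then $\limsup S_{[0,t_n]}(u_n)<\infty$. Moreover $u_n^j(t)\rightharpoonup v^j(t)$ whenever $s_n^j\le t\le s_n^j+(\rho_n^j)^{-2}t_n$ for all large $n$.
\end{proposition}

\begin{lemma}\label{bad}
Let $u_n$ be solutions on $[0,b_n]$ with bounded mass and $S_{[0,b_n]}(u_n)\to\infty$. Along a subsequence, there are $g_n\in\cG$ of scale $\rho_n\lesssim b_n^{1/2}$ and times $s_n$, with $s_n\equiv0$ or $s_n\to-\infty$, such that
$$
e^{-is_n\Delta}g_nu_n(0)\rightharpoonup\phi\ne0.
$$
Moreover, $(u_n)$ has a limit $v$ of mass $M(\phi)$ whose $L^q_{t,x}$ norm diverges at its final time. If $s_n\equiv0$, then $v$ is the forward evolution of $\phi$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{profile} to $u_n(0)$, and let $B$ be the set of $j$ for which $v^j$ does not scatter forward. By the small data theory, $B$ is finite and $s^j_n\not\to+\infty$ for $j\in B$. It is nonempty, since otherwise we could take $t_n=b_n$.

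For $j\in B$ choose $T^j_k\nearrow T^j$ with $T^j_k>\lim_ns_n^j$, and put
$$
t_n^k:=\min_{j\in B}\,(\rho_n^j)^2(T_k^j-s_n^j).
$$
For each $k$, $S_{[0,t_n^k]}(u_n)$ stays bounded, so $t_n^k<b_n$ for large $n$. After a diagonal extraction, the minimum is attained at the same index $j(k)$ for all large $n$. Some $j$ equals $j(k)$ for infinitely many $k$. For this $j$ we have $(\rho_n^j)^2\lesssim b_n$. On each compact subset of $(\lim s_n^j,T^j)$, the copies $u_n^j$ are bounded in $L^q_{t,x}$ and converge weakly to $v^j$. Hence they converge in $L^2_{loc}$.
\end{proof}

\begin{definition}
A compact family is a set $\cO=\cG\cK$ which is invariant under the flow, where $\cK$ is a nonempty compact subset of $L^2$ whose elements have the same mass $m>0$.
\end{definition}

After enlarging $\cK$ within $\cO$, every maximal solution in $\cO$ can be written as
$$
v(t,x)=N(t)^{\frac d2}e^{ix\cdot\xi(t)}f_t\bigl(N(t)(x-x(t))\bigr),\qquad f_t\in\cK,
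$$
where $N$ and $\xi$ are locally Lipschitz and
\begin{equation}\label{const}
|N'|+|\xi'|\lesssim N^3.
\end{equation}
Moreover, $v$ exists on $|t'-t|\le c_0N(t)^{-2}$, and its $L^q_{t,x}$ norm there is $\sim1$. These are the usual local constancy properties of almost periodic solutions \cite[Section 5]{kv}. The constants depend only on $\cK$. Fix $c_1\ll c_0$ and call $J$ \emph{characteristic} if $\int_JN^2\,dt=c_1$. On such an interval $N$ is comparable to a constant and $S_J(v)\lesssim1$.

\begin{proposition}\label{family}
Let $u_n$ be solutions on compact intervals $I_n$, with bounded mass and $S_{I_n}(u_n)\to\infty$. Then there is a compact family in which every maximal solution is a limit of $(u_n)$.
\end{proposition}

\begin{proof}
Consider the limits of $(u_n)$ whose $L^q_{t,x}$ norm diverges at their final time. By Lemma~\ref{bad} there is at least one. The same lemma, applied to a minimizing sequence, shows that one of them has the least mass. Call it $v$, and let $T$ be its final time.

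Let $t_n\nearrow T$ and apply Lemma~\ref{bad} to $v(t_n+\cdot)$. Minimality gives $M(\phi)\ge M(v)$, so $e^{-is_n\Delta}g_nv(t_n)\to\phi$ strongly. If $s_n\to-\infty$, the backward free evolution of $v(t_n)$ tends to zero in $L^q_{t,x}$. This contradicts $S_{[t_1,t_n]}(v)\to\infty$. Hence $g_nv(t_n)\to\phi$.

So the orbit of $v$ near $T$ is precompact modulo $\cG$. The set $\cO$ of all strong limits of $g_nv(t_n)$, with $t_n\nearrow T$ and $g_n\in\cG$, therefore has the form $\cG\cK$ with $\cK$ compact (cf.\ \cite{tvz}). If $g_nv(t_n)\to f$, the corresponding copies of $v$ converge in $\cS$ to the solution with datum $f$ on each compact subinterval of its lifespan. Their $L^q_{t,x}$ norms stay bounded there, so the corresponding times for $v$ tend to $T$. Thus this solution stays in $\cO$ and is a limit of $(u_n)$.
\end{proof}

\begin{lemma}\label{global}
Every compact family contains a solution defined on $\R$ with $N(t)\le1$.
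\end{lemma}

\begin{proof}
Take a maximal solution in the family, with lifespan $I$. For compact $J\subset I$ let $A_J:=\max_{t\in J}N(t)^2\operatorname{dist}(t,\partial J)$. Suppose that $A_J$ is bounded. Then $I$ has a finite endpoint $T$, and $N(t)^2|T-t|\lesssim1$ near $T$. By compactness of $\cK$, the mass in cubes of side $\eps|T-t|^{1/2}$ is then uniformly small for small $\eps$. This contradicts Theorem~\ref{KK} or its time reversal.

Hence $A_{J_n}\to\infty$ for some $J_n$. If the maximum is attained at $t_n$, then $N(t)^2\le2N(t_n)^2$ for $|t-t_n|\le\frac12A_{J_n}N(t_n)^{-2}$. Pass to a subsequence with $f_{t_n}\to f\in\cK$. By continuous dependence, the solution with datum $f$ has bounded frequency scale. It is therefore global, and we rescale it to get $N\le1$.
\end{proof}

\section{Long-time estimates}

Let $v$ be a solution on a compact interval $J$. For $f\in L^q_{t,x}$ and $G\in L^{q'}_{t,x}$ set
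$$
\|f\|_Y:=\sup_{y\in\R^d}\|W^{\frac12}\tau_yf\|_{2,2},\qquad\|G\|_{Y^*}:=\sup_{\|f\|_Y\le1}\Bigl|\int_J\int G\bar f\Bigr|.
$$
By H\"older's inequality, $\|f\|_Y<\infty$. Both $Y$ and $L^q_{t,x}$ are preserved by multiplication by bounded functions and by spatial convolution with finite measures.

Given $\Lambda>0$, write $\ell:=P_{\le4\Lambda}v$. In the next two lemmas we assume that
\begin{equation}\label{H}
\int_J\Bigl|\Im\int a\,\bar\ell\,P_{\le4\Lambda}F(v)\,dx\Bigr|\,dt\le\|a\|_{\infty,\infty}
\end{equation}
for all real $a(t,x)$ with spectrum in $|\eta|\le\Lambda$. We let $w\in C_tL^2_x\cap L^q_{t,x}$ solve $iw_t+\Delta w=G\in L^{q'}_{t,x}$ on $J$.

\begin{lemma}\label{transport}
Let $U:=(\Lambda^{-1}+|x|)^{-2}*|\ell|^2$. Suppose that $w$ has spectrum in $|\eta|\ge L/2$, where $L\gg\Lambda$. Then, for $Z=Y$ and for $Z=L^q_{t,x}$,
$$
\sup_y\|U^{\frac12}\tau_yw\|_{2,2}^2\lesssim\frac\Lambda L\,\mathcal B,\qquad\mathcal B:=\|w\|_{\infty,2}^2+\|G\|_{Z^*}\|w\|_Z.
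$$
\end{lemma}

\begin{proof}
The hypotheses are invariant under translation of $w$, so we take $y=0$. Write $w$ as a sum of pieces $\Pi w$, with $O(1)$ pieces for each dyadic $L'\gtrsim L$. Here $\Pi$ is a multiplier whose kernel is bounded in $L^1$ and whose symbol is supported where $\pm\eta_j\gtrsim L'$, for some sign and some $j$. Consider a piece with $\eta_1\gtrsim L'$.

Let $R\ge\Lambda^{-1}$ and $\Psi(x,y):=\Pi w(x)\ell(y)$, and evaluate $\Phi$ and $\psi$ at $(x_1-y_1)/R$. Then
\begin{align*}
\frac d{dt}\iint\Phi|\Psi|^2={}&\frac2R\Im\iint\overline{\psi\Psi}\,(\partial_{x_1}-\partial_{y_1})(\psi\Psi)\\
&+2\Im\int b\,\overline{\Pi w}\,\Pi G\,dx+2\Im\int a\,\bar\ell\,P_{\le4\Lambda}F(v)\,dy,
\end{align*}
where $b(x):=\int\Phi|\ell(y)|^2\,dy$ and $a(y):=\int\Phi|\Pi w(x)|^2\,dx$.

On the spectrum of $\psi\Psi$, the symbol of $-i(\partial_{x_1}-\partial_{y_1})$ is at least $cL'-9\Lambda\gtrsim L'$. So the first term is $\gtrsim L'R^{-1}\|\psi\Psi\|_2^2$. Since $b$ is bounded, the time integral of the second term is $O(\|G\|_{Z^*}\|w\|_Z)$. The function $a$ has spectrum in $|\eta|\le\Lambda$, so by \eqref{H} the time integral of the third term is $O(\|w\|_{\infty,2}^2)$. Therefore
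$$
\int_J\iint_{|x-y|\le R}|\Pi w(x)|^2|\ell(y)|^2\lesssim\frac R{L'}\,\mathcal B.
$$
Multiply by $R^{-2}$ and sum over $R=2^k\Lambda^{-1}$, $k\ge0$. This gives $\|U^{1/2}\Pi w\|_{2,2}^2\lesssim\mathcal B\Lambda/L'$. Now take square roots and sum over the pieces.
\end{proof}

\begin{lemma}\label{smooth}
For each $0<\eps<1$ there are $\kappa,\delta>0$ with the following property. Assume \eqref{H} with $\Lambda\le\kappa L$, and
\begin{itemize}
\item if $d\le2$, that $\|v-\ell\|_{q,q}^q\le\delta$;
\item if $d\ge3$, that $v$ lies in a given compact family, with $N(t)\le\delta\Lambda$ and $|\xi(t)|\le\Lambda$ on $J$.
\end{itemize}
If $w$ has spectrum in $|\eta|\ge L$, then
$$
\|w\|_\cS+\eps^{-1}\|w\|_Y\lesssim\inf_{t\in J}\|w(t)\|_2+\|G\|_{Y^*}.
$$
The implicit constant does not depend on $\eps$ or $J$.
\end{lemma}

\begin{proof}
We first compare $W$ with $U$. Let $d\le2$. Since $\ell$ has spectrum in $|\eta|\le8\Lambda$, we have $|\ell|^2\lesssim\Lambda^{d-2}U$ and $|\ell|\lesssim\Lambda^{d/2}$. As $p\ge2$, this gives $|\ell|^p\lesssim U$. Hence $W\lesssim U+|v-\ell|^p$.

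Let $d\ge3$. For small $\delta$, $\ell$ has mass $\gtrsim1$ within distance $O(1/N(t))$ of $x(t)$. So $U\gtrsim N^2\langle N(x-x(t))\rangle^{-2}$. By compactness of $\cK$, we get $W\le C_\eps U+W'$ with $\|W'\|_{\infty,d/2}\le\eps^2$.

In both cases, for small $\delta$ and $\kappa$, H\"older's inequality and Lemma~\ref{transport} give
\begin{equation}\label{gain}
\|w\|_Y\lesssim\eps\bigl(\|w\|_\cS+\|G\|_{Z^*}^{1/2}\|w\|_Z^{1/2}\bigr),
\end{equation}
even if the spectrum of $w$ only lies in $|\eta|\ge L/2$. With $Z=Y$ this yields $\|w\|_Y\lesssim\eps(\|w\|_\cS+\|G\|_{Y^*})$.

It remains to show that $\|w\|_\cS\lesssim\|w(t_0)\|_2+\|G\|_{Y^*}$ for each $t_0\in J$. If $d\ge3$, then $\|f\|_Y\lesssim\|f\|_X$. So $\|G\|_{X'}\lesssim\|G\|_{Y^*}$, and the Strichartz estimate applies. If $d\le2$, let $f$ solve $if_t+\Delta f=P_{>L/2}H$ with $f(t_1)=P_{>L/2}f_1$. The Strichartz estimate and \eqref{gain} with $Z=L^q_{t,x}$ give
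$$
\|f\|_{\infty,2}+\|f\|_Y\lesssim\|f_1\|_2+\|H\|_{q',q'}.
$$
Integrate $\frac d{dt}\langle w,f\rangle$ between $t_0$ and $t_1$, and take the supremum over $t_1$, $f_1$ and $H$. This proves the claim.
\end{proof}

We now prove a form of Dodson's long-time Strichartz estimate \cite{dod-def} with no restriction on the mass. For solutions in a compact family, $\nu_K$ is defined using their frequency center $\xi(t)$, and $\mu(I):=\int_IN^3\,dt$.

\begin{proposition}\label{long}
For every compact family there is a bounded function $\gamma$, with $\gamma(K)\to0$ as $K\to\infty$, such that
$$
\nu_K(I)\le\gamma(K)\bigl(1+K^{-1}\mu(I)\bigr)
$$
for all $K>0$, all solutions in the family, and all compact intervals $I$ on which $N\le1$.
\end{proposition}

\begin{proof}
Let $\theta$ be small, and let $\kappa,\delta$ be given by Lemma~\ref{smooth} with $\eps=\theta$. Choose $\delta_1\ll\delta$ with $\delta_1^{p/2}\le\theta^2$, then $\eta$ with $\eta^2\ll\delta_1\kappa\theta$, and then a large $A\ge\delta^{-1}$. Put $L:=\theta K$ and $\Lambda:=\kappa L$.

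Divide $I$ into characteristic intervals, the last one possibly incomplete. Call such an interval bad if $N>\Lambda/A$ somewhere on it. The number $n_0$ of bad intervals is $O(1+A\mu(I)/\Lambda)$, and $n_0=0$ if $\Lambda\ge A$. Each contributes $O(1)$ to $\nu_K(I)$. By \eqref{const}, the rest of $I$ can be cut into
$$
n_1\lesssim1+n_0+\Lambda^{-1}\mu(I)+\delta_1^{-1}\bigl(\nu_L(I)+\nu_\Lambda(I)\bigr)
$$
intervals $J$ on which $\xi$ varies by at most $\Lambda$ and $\nu_L(J)+\nu_\Lambda(J)\le\delta_1$.

Fix such a $J$. After a Galilean transformation, $|\xi|\le\Lambda$ on $J$. By \eqref{p2} and Lemma~\ref{flux}, the hypotheses of Lemma~\ref{smooth} hold. Let $w:=P_{>L}v$. If $A$ is large, compactness of $\cK$ gives $\|w\|_{\infty,2}\le\eta_K\le\eta$, where $\eta_K\to0$ as $K\to\infty$ because $N\le1$. By \eqref{p4}, $\|P_{>L}F(v)\|_{Y^*}^2\lesssim\nu_L(J)$. Thus Lemma~\ref{smooth} gives
$$
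\|w\|_Y^2+\|w\|_{q,q}^q\lesssim(\theta^2+\delta_1^{p/2})\bigl(\eta_K^2+\nu_L(J)\bigr).
$$
By \eqref{p3}, $\Omega_K\lesssim\theta\Omega_L+\Omega_K[w]$. Hence $\nu_K(J)\lesssim\theta^2(\eta_K^2+\nu_L(J))$. Summing,
$$
\nu_K(I)\lesssim\theta^2\nu_L(I)+\eta_K^2n_1+n_0,
$$
with a constant that does not depend on the parameters.

Let $x_K:=\nu_K(I)/(1+K^{-1}\mu(I))$. If $\theta$ is small enough, our choices give
$$
x_K\le\tfrac14x_{\theta K}+\tfrac14x_{\kappa\theta K}+e(K).
$$
Here $e$ is bounded, tends to zero as $K\to\infty$, and does not depend on $v$ or $I$. Since $\sup_Kx_K\lesssim S_I(v)<\infty$, we get $x_K\le2\sup e$. So the supremum $\gamma(K)$ of $x_K$ over all $v$ and $I$ is bounded. It satisfies the same inequality, which forces $\limsup_{K\to\infty}\gamma(K)=0$.
\end{proof}

\section{Finite energy in compact families}

\begin{proposition}\label{energy}
Every compact family contains a function $f\in H^1$ with $E(f)\le0$.
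\end{proposition}

Let $v$ be the solution given by Lemma~\ref{global}. We distinguish two cases, according to whether $\int_0^\infty N^3\,dt$ is finite.

\begin{lemma}\label{cascade}
If $\int_0^\infty N^3\,dt<\infty$, then a Galilean transform of $v$ lies in $H^1$ and has zero energy.
\end{lemma}

\begin{proof}
Let $\mu_t:=\int_t^\infty N^3$. By \eqref{const}, after a Galilean transformation we have $N(t)+|\xi(t)|\lesssim\mu_t$. We claim that $\|\nabla v(t)\|_2\lesssim\mu_t$. The lemma then follows from conservation of energy.

By time translation and scaling, it suffices to treat $t=0$ when $\mu_0$ equals a small constant, so that $N,|\xi|\le1$ on $[0,\infty)$. Fix a small $\eps$. By Proposition~\ref{long}, there are constants $\Lambda$ and $L$, depending only on the family, such that Lemma~\ref{smooth} applies on every $[0,T]$ and $\nu_L([0,\infty))\le1$. Let $w:=P_{>L}v$. By \eqref{p4} and Lemma~\ref{smooth}, $\|P_{>L}F(v)\|_{Y^*}+\|w\|_Y\lesssim1$.

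For $|h|\le L^{-1}$, the function $w_h:=\tau_hw-w$ solves the Schr\"odinger equation with source
$$
G_h=P_{>L}\delta_hF(v)+(1-e^{ih\cdot\xi(t)})\tau_hP_{>L}F(v).
$$
As in the proof of \eqref{p4}, the first term has $Y^*$ norm $\lesssim\sum_\pm\|W^{1/2}\delta_{\pm h}v\|_{2,2}$. By \eqref{p2},
$$
|\delta_{\pm h}v|\lesssim L|h|\Omega_L+|w_{\pm h}|+|h|\,|\tau_{\pm h}w|.
$$
Therefore $\|G_h\|_{Y^*}\lesssim\|w_h\|_Y+L|h|$. Apply Lemma~\ref{smooth} to $w_h$ and absorb $\|w_h\|_Y$. This gives $\|w_h(0)\|_2\lesssim\|w(T)\|_2+L|h|$. As $T\to\infty$, both $N(T)$ and $\xi(T)$ tend to zero, and hence so does $\|w(T)\|_2$. Thus $\|w_h(0)\|_2\lesssim L|h|$, and so $\|\nabla v(0)\|_2\lesssim1$.
\end{proof}

From now on assume that $\int_0^\infty N^3\,dt=\infty$. The next lemma is a version of the smoothing of $N$ in \cite{dod-foc}.

\begin{lemma}\label{radius}
For each $0<\eps<1$ there is a locally Lipschitz function $R$ on $[0,\infty)$ with $\eps^{-1}\le RN\le C_\eps$ and $|R'|\lesssim RN^2$, such that for all $T$,
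$$
\int_0^T\frac{R'^2}R\,dt\lesssim\eps^{-1}+\eps^2\int_0^T\frac{N^2}R\,dt.
$$
\end{lemma}

\begin{proof}
Use the variable $\sigma=\int_0^tN^2$, and extend $N$ by a constant for $\sigma<0$. By \eqref{const}, $\log N$ is Lipschitz in $\sigma$. Let $B:=\eps^{-4}$ and
$$
\tilde N(\sigma):=\max_{0\le b\le B}\ \min_{[\sigma-b,\,\sigma-b+B]}N.
$$
Then $\log\tilde N$ has the same Lipschitz bound, and $e^{-CB}N\le\tilde N\le N$. The set $\{\tilde N\ge\lambda\}$ is the union of the components of $\{N\ge\lambda\}$ of length at least $B$. It follows that $\tilde N$ is locally constant where $\tilde N<N$. It also follows, by the coarea formula and $\tilde N\le1$, that on any interval
$$
\int|\tilde N_\sigma|\,d\sigma\le2+\frac2B\int\tilde N\,d\sigma.
$$
Set $R:=(\eps\tilde N)^{-1}$. Then $\int N^2R^{-1}\,dt=\eps\int\tilde N\,d\sigma$, while
$$
\int\frac{R'^2}R\,dt=\frac1\eps\int\frac{\tilde N_\sigma^2N^2}{\tilde N^3}\,d\sigma\lesssim\frac1\eps\int|\tilde N_\sigma|\,d\sigma.
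$$
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{energy}]
Fix $\eps$, and let $R$ be as in Lemma~\ref{radius}. We may assume that $\xi(0)=0$. Let $T$ be large, such that $[0,T]$ is a union of consecutive characteristic intervals. Let $K:=C\mu([0,T])$, with $C$ so large that $|\xi|\le K/4$ on $[0,T]$. Below, $o(\cdot)$ refers to the limit $T\to\infty$. By Proposition~\ref{long},
\begin{equation}\label{small}
\nu_K([0,T])+\nu_{K/4}([0,T])=o(1).
\end{equation}

\emph{The Morawetz identity.} The function $z:=P_{\le K}v$ solves $iz_t+\Delta z=F(z)+\cE$, where $\cE:=P_{\le K}F(v)-F(z)$. Let $\Psi(x,y):=z(x)z(y)$, $\partial:=\nabla_x-\nabla_y$ and $D:=\nabla-i\xi(t)$. Let $a:=(R(t)^2+|\cdot|^2)^{1/2}$, evaluated at $x-y$, and
$$
\cM(t):=\frac12\iint\nabla a\cdot\Im(\bar\Psi\,\partial\Psi)=\iint\nabla a\cdot\Im(\bar zDz)(x)\,|z(y)|^2.
$$
The two expressions agree, whatever the value of $\xi(t)$, because $\nabla a$ is odd. By compactness of $\cK$ and $N\le1$, we have $|\cM|\lesssim\|Dz\|_2=o(K)$ uniformly on $[0,T]$.

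Apart from the terms containing $\cE$, the local conservation laws are
\begin{gather*}
\partial_t|z|^2=-2\operatorname{div}\Im(\bar z\nabla z),\\
\partial_t\Im(\bar zz_j)=-2\bigl(\Re(\bar z_jz_k)\bigr)_k+\bigl(\tfrac12\Delta|z|^2+\tfrac2{d+2}|z|^q\bigr)_j.
\end{gather*}
They give
\begin{equation}\label{mor}
\begin{split}
\cM'={}&\iint a_{jk}\Re(\overline{\partial_j\Psi}\,\partial_k\Psi)-\frac2{d+2}\iint\Delta a\,|z(x)|^q|z(y)|^2\\
&-\iint\Delta^2a\,|\Psi|^2+\frac12\iint\nabla a_t\cdot\Im(\bar\Psi\,\partial\Psi)+\mathrm{Err}.
\end{split}
\end{equation}
Here, with $b:=\nabla a*|z|^2$ and $c(y):=\int\nabla a(x-y)\cdot\Im(\bar zDz)(x)\,dx$,
$$
\mathrm{Err}=\Re\int\bigl(2b\cdot\overline{Dz}+\bar z\operatorname{div}b\bigr)\cE+2\Im\int c\,\bar z\cE.
$$

\emph{The error.} Since $|\nabla a|\le1$ and $|\nabla^2a|\lesssim R^{-1}\le N$, we have $|b|+K^{-1}|c|\lesssim1$ and $|\nabla b|+K^{-1}|\nabla c|\lesssim N$. In particular $c=P_{\le K/8}c+O(N)$. Because $\Im(\bar z\cE)=\Im(\bar zP_{\le K}F(v))$, Lemma~\ref{flux} applies to the contribution of $P_{\le K/8}c$. Using \eqref{p2} for the other terms,
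$$
|\mathrm{Err}|\lesssim K\int W\Omega_{K/4}^2+K\int|\cE|\Omega_K+N\int|\cE||v|.
$$
By \eqref{F1} and \eqref{p2}, $|\cE|\lesssim|P_{>K}F(v)|+W\Omega_K+\Omega_K^{1+p}$. Write $\dot\nu:=\int(W\Omega_K^2+\Omega_K^q)\,dx$. Then \eqref{p1}, \eqref{p4} and H\"older's inequality give
$$
\int|\cE|\Omega_K\lesssim\dot\nu,\qquad\int|\cE||v|\lesssim\dot\nu^{1/2}\|v\|_q^{q/2}.
$$
Also $\int_0^TN^2\|v\|_q^q\,dt\lesssim\int_0^TN^4\,dt\lesssim K$. By \eqref{small} we conclude that $\int_0^T|\mathrm{Err}|\,dt=o(K)$.

\emph{The main terms.} The weight satisfies
$$
\frac{R^2}{a^3}\le\nabla^2a\le\frac1R,\qquad|\Delta^2a|\lesssim R^{-3},\qquad|\nabla a_t|\le\frac{R|R'|}{a^2}.
$$
So the term containing $a_t$ is at most $\eps\iint R^2a^{-3}|\partial\Psi|^2+C\eps^{-1}R'^2/R$ in absolute value. Let $\Gamma:=\int_0^TN^2R^{-1}\,dt$. By Lemma~\ref{radius}, $\int_0^TR^{-3}\,dt\le\eps^2\Gamma$ and $K\lesssim_\eps\Gamma$. Integrate \eqref{mor} and use Lemma~\ref{radius} once more. For $T$ large depending on $\eps$, we obtain
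\begin{equation}\label{avg}
\int_0^T\frac1R\Bigl\{(1-\eps)\iint\frac{R^3}{a^3}|\partial\Psi|^2-\frac{4m}q\|z\|_q^q-C\eps N^2\Bigr\}\,dt\le0.
\end{equation}

\emph{Passage to the limit.} The integral in \eqref{avg} is nonpositive over at least one characteristic interval. Pass to the copy of $v$ for which this interval is $[0,t_\eps]$ and the datum lies in $\cK$, with $N(0)=1$ and $\xi(0)=0$. The inequality keeps its form, since $|\partial\Psi|$ is Galilean covariant. Now $t_\eps\sim c_1$ and $R\gtrsim\eps^{-1}$, and $R(0)/R(t)\sim1$ is uniformly Lipschitz. The transformed cutoff has a kernel bounded in $L^1$, and its symbol equals $1$ for $|\eta|\le K/2$.

Let $\eps\to0$ and $K\to\infty$ along a sequence for which the data converge in $\cK$, $t_\eps\to t_*>0$, and $R(0)/R(t)\to\varpi(t)\sim1$. Then $z$ converges in $C_tL^2_x\cap L^q_{t,x}$ to a solution $\tilde v$ in the family. By weak lower semicontinuity on compact sets, $\tilde\Psi(x,y):=\tilde v(x)\tilde v(y)$ satisfies
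$$
\int_0^{t_*}\varpi(t)\Bigl\{\|\partial\tilde\Psi\|_2^2-\frac{4m}q\|\tilde v\|_q^q\Bigr\}\,dt\le0.
$$
Choose $t$ at which both terms are finite and their difference is nonpositive, and let $f:=\tilde v(t)$. Then $\iint|\eta-\eta'|^2|\hat f(\eta)|^2|\hat f(\eta')|^2<\infty$, so $f\in H^1$. Moreover
\begin{equation}\label{E0}
\|\partial\tilde\Psi\|_2^2-\frac{4m}q\|f\|_q^q=4mE_0(f),\qquad E_0(f):=E(f)-\frac{|\cP(f)|^2}{2m}.
\end{equation}
Since $E_0(f)=E(e^{-ix\cdot\cP(f)/m}f)$, the proposition follows.
\end{proof}

\section{Modified energy increment}

In this section $u$ is as in Theorem~\ref{T2}, and constants may depend on $u$. We may assume that $s_1(d)<s<\frac12$. The letter $N$ now denotes a large number, and we take $\xi(t)\equiv0$. Set
$$
v(t,x):=N^{-\frac d2}u(N^{-2}t,N^{-1}x),\qquad\text{so that}\quad\|v(0)\|_{\dot H^s}\lesssim N^{-s}.
$$

\begin{proposition}\label{increment}
There is a constant $L_*$ such that for every large $N$ there are $t_N<T^*$ and $z_N\in H^1$ with the following properties. With $T:=N^2t_N$, we have $\|P_{>L_*}v(t)\|_2\le\eta_0$ on $[0,T]$. As $N\to\infty$,
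$$
t_N\to T^*,\qquad\|v(T)-z_N\|_2\to0,\qquad\limsup E(z_N)\le0,\qquad\|\nabla z_N\|_2\gtrsim1.
$$
\end{proposition}

\begin{proof}[Proof for $d\le2$]
Let $\eta\le\eta_0$ be a small constant, chosen below. Let $T$ be the first time at which $\|P_{>1}v\|_2=\eta$. It exists by \eqref{lwp}, and $t_N\to T^*$ because $u$ is continuous in $L^2$ on $[0,T^*)$. For $J\subset[0,T]$ put
$$
w_L:=P_{>L}v,\qquad b_L(J):=\|w_L\|_Y^2+\|w_L\|_{q,q}^q.
$$
This quantity is subadditive in $J$, and $b_{L'}\lesssim b_L$ for $L'\ge2L$.

Let $c:=\frac1{20}$. Since $F$ is a polynomial of degree at most five, $P_{>L}F(P_{\le cL}v)=0$. Also $|P_{\le cL}v|^p$ is bounded by a constant times an average of translates of $W$. So \eqref{F1} gives
$$
\|P_{>L}F(v)\|_{Y^*}\lesssim\|w_{cL}\|_Y.
$$
By \eqref{fluxid}, the left side of \eqref{H} is therefore $O(\|a\|_{\infty,\infty}b_{c\Lambda}(J))$.

Fix an integer $A\ge1+\frac4s$ and apply Lemma~\ref{smooth} with $\eps\ll c^A$. We obtain constants $\delta_1$ and $C_1$ with the following property. If $\eta^2\le\delta_1$, $L_0\ge1$ and $b_{L_0}(J)\le\delta_1$, then
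\begin{equation}\label{rec}
b_L(J)\le c^{2A}\Bigl(b_{cL}(J)+\inf_{t\in J}\|w_L(t)\|_2^2\Bigr)\qquad\text{for }L\ge C_1L_0.
\end{equation}
(The $L^q_{t,x}$ term is acceptable because $q>2$ and $\delta_1$ is small.) Take $j$ large, with $c^{-j}\ge C_1$, and let $B:=c^{-2j}$. Iterating \eqref{rec} $j$ times, we get for small $\eta$
$$
b_{BL_0}(J)\le CB^{-A}\delta_1+\eta^2\le B^{1-A}\delta_1.
$$
So if $b_{L_0}\le\delta_1$ on all intervals of length at most $h$, then $b_{BL_0}\le\delta_1$ on all intervals of length at most $B^{A-1}h$. By \eqref{lwp}, for small $\eta$ we can start this induction with $L_0=1$ and $h\sim1$. Since $T\lesssim N^2$, we find $L_0\lesssim N^{s/2}$ with $b_{L_0}([0,T])\le\delta_1$.

Now iterate \eqref{rec} on $[0,T]$, using $\|w_L(0)\|_2\lesssim(NL)^{-s}$. With $K:=N^s$ we obtain
$$
b_L([0,T])\lesssim(L_0/L)^{2A}+(NL)^{-2s}=o(K^{-2})\qquad\text{for }L\sim K.
$$
Let $z:=P_{\le K}v$ and $z_N:=z(T)$. Lemma~\ref{smooth} gives $\|v(T)-z_N\|_2\to0$, and hence $\|\nabla z_N\|_2\ge\eta-o(1)$. Also $\|\nabla z(0)\|_2\lesssim K^{1-s}N^{-s}\to0$. It remains to bound
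$$
E(z(T))-E(z(0))=\Im\int_0^T\!\!\int\overline{(-\Delta z+F(z))}\,\cE,\qquad\cE:=P_{\le K}F(v)-F(z).
$$

This is a sum of multilinear expressions with at most ten factors $v$. Split each factor as $P_{\le K/100}v+w$, where $w:=w_{K/100}$. The multilinear map defining $\cE$ vanishes when all its input frequencies are at most $K/5$. Since the frequencies in the integral sum to zero, every nonzero term contains two factors $w$, one of them inside $\cE$. We keep these two factors. In the terms with $F(z)$, we bound $p$ other factors of $F(z)$ in $L^\infty$, at a total cost $K^{dp/2}=K^2$. In the other terms the Laplacian costs $K^2$. What remains is dominated by averages of $|\tau_yw|^2\tau_{y'}W$. So the increment is $O(K^2\|w\|_Y^2)=o(1)$.
\end{proof}

For the rest of this section $d\ge3$. Define
$$
\|f\|_*^2:=\int\min\{|\eta|,N\}\,|\hat f(\eta)|^2\,d\eta.
$$

\begin{lemma}\label{weak}
Let $v$ be any solution on $[0,T]$ with $M(v)\lesssim1$, $T\lesssim N^2$ and $\|v(t)\|_*\le1$. For every $\eps>0$, if $L$ and $N$ are large enough depending on $\eps$, then every solution of $iw_t+\Delta w=G$ on $[0,T]$ obeys
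$$
\|W^{\frac12}P_{>L}w\|_{2,2}\le\eps\bigl(\|w(0)\|_2+\|G\|_{X'}\bigr).
$$
\end{lemma}

\begin{proof}
We have $\|P_{>\Lambda}v(t)\|_2^2\le\Lambda^{-1}+N^{-1}$. So by \eqref{lwp}, $\|v\|_\cS\lesssim1$ on intervals of length at most one. On such an interval, $\|\delta_hv\|_{q,q}^2\lesssim\|\delta_hv(t_0)\|_2^2\lesssim|h|+N^{-1}$. Hence for every $J\subset[0,T]$,
\begin{equation}\label{nuN}
\nu_N(J)\lesssim N^{-1}(1+|J|).
\end{equation}

\emph{Step 1: a single scale.} Let $\lambda>0$, $|J|\le\lambda^2$, $\|f\|_2\le1$, and $\Sigma:=\{(t,x):t\in J,\ |v|\ge\lambda^{-d/2}\}$. We claim that, uniformly in all these choices,
\begin{equation}\label{single}
\lambda^{-2}\iint_\Sigma|e^{it\Delta}P_{>L}f|^2\to0\qquad\text{as }L,N\to\infty.
\end{equation}
Suppose that this fails along a sequence, whose index we suppress. We have $|\Sigma|\lesssim\lambda^{d+2}$, and by H\"older's inequality
\begin{equation}\label{hol}
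\lambda^{-2}\iint_\Sigma|g|^2\le\bigl(\lambda^{-d-2}|\Sigma|\bigr)^{\frac2{d+2}}\|g\|_{q,q}^2.
\end{equation}
For small $c$, $|P_{\le c/\lambda}v|\le\frac12\lambda^{-d/2}$. This gives $\lambda^{-d-2}|\Sigma|\lesssim\lambda+N^{-1}$. So we must have $\lambda\gtrsim1$.

Apply the linear part of Proposition~\ref{profile} to $P_{>L}f$. By \eqref{hol}, the contribution of some single profile to \eqref{single} does not tend to zero. Let $r$ be the spatial scale of this profile and $\zeta$ its frequency center. Approximate its free evolution in $L^q_{t,x}$ by a bounded function of compact support. Along a subsequence we obtain a constant $A$ and tubes
$$
\mathcal T=\{|t-t_0|\le Ar^2,\ |x-x_0-2t\zeta|\le Ar\}\qquad\text{with}\quad|\Sigma\cap\mathcal T|\gtrsim\lambda^2r^d.
$$
Since $|\Sigma\cap\mathcal T|\lesssim\min\{r,\lambda\}^{d+2}$, it follows that $r\sim\lambda$. Then $|J|\gtrsim\lambda^2$, so $\lambda\lesssim N$, and
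\begin{equation}\label{tube}
\iint_{\Sigma\cap\mathcal T}|v|^2\gtrsim\lambda^2.
\end{equation}
The profile is a nonzero weak limit, so $L\le|\zeta|+O(r^{-1})$. Thus $|\zeta|\to\infty$.

We may assume that $\zeta=|\zeta|e_1$ and $x_0=0$. Let $\ell:=P_{\le4N}v$, and evaluate $\Phi$ and $\psi$ at $(x_1-2t|\zeta|)/(Ar)$. Then
$$
\frac d{dt}\int\Phi|\ell|^2=-\frac{2|\zeta|}{Ar}\int|\psi\ell|^2+\frac2{Ar}\Im\int\overline{\psi\ell}\,\partial_1(\psi\ell)+2\Im\int\Phi\,\bar\ell\,P_{\le4N}F(v).
$$
As $r\gtrsim1$, we have $\|\psi\ell\|_{H^{1/2}}\lesssim\|\ell\|_{H^{1/2}}\lesssim1$. By Lemma~\ref{flux} and \eqref{nuN},
$$
|\zeta|\int_J\int|\psi\ell|^2\lesssim\lambda+|J|+\lambda N^{-1}(1+|J|)\lesssim\lambda^2.
$$
Since $|\zeta|\to\infty$ and $\|v-\ell\|_{\infty,2}\to0$, this contradicts \eqref{tube}. So \eqref{single} holds.

\emph{Step 2: summing the scales.} Let $H:=W^{1/2}h$ with $h\in L^2_{t,x}$, and let
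$$
B(G,H):=\iint_{0<t'<t<T}\langle e^{i(t-t')\Delta}P_{>L}G(t'),H(t)\rangle\,dt'\,dt.
$$
Write $G=\tilde W^{1/2}g$, where $\tilde W:=(|G|/\|G(t)\|_{2d/(d+2)})^{4/(d+2)}$. Then $\|\tilde W\|_{\infty,d/2}\le1$ and $\|g\|_{2,2}=\|G\|_{X'}$. Let $G_j$, $g_j$ be the restrictions of $G$, $g$ to $\{2^{-j}\le\tilde W<2^{1-j}\}$. Define $H_l$, $h_l$ in the same way using $W$. The time slices of these sets have measure $O(2^{jd/2})$ and $O(2^{ld/2})$. Hence, on any time interval,
$$
\|G_j\|_{2,a'}\lesssim2^{j\vartheta(a)}\|g_j\|_{2,2},\qquad\|H_l\|_{2,b'}\lesssim2^{l\vartheta(b)}\|h_l\|_{2,2}.
$$

Take a Whitney decomposition of $\{t'<t\}$ into squares $J'\times J$. Let $B_k$ be the contribution of the squares of side $2^k$. The function $\vartheta$ changes sign at $\frac{2d}{d-2}$. So Lemma~\ref{KT} and Cauchy--Schwarz over the squares give
\begin{equation}\label{off}
|B_k(G_j,H_l)|\lesssim2^{-c|j-k|-c|l-k|}\|g_j\|_{2,2}\|h_l\|_{2,2}.
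\end{equation}
Now suppose that $|j-k|+|l-k|\le A$. On $J'$, H\"older's inequality gives $\|G_j\|_{q',q'}\lesssim_A\|g_j\|_{2,2}$. So $f:=\int_{J'}e^{-it'\Delta}G_j\,dt'$ obeys the same bound in $L^2$. Apply \eqref{single} with $\lambda^2=2^l$ on $O_A(1)$ pieces of $J$, and sum over the squares. This gives
$$
|B_k(G_j,H_l)|\le C_A\,o(1)\|g_j\|_{2,2}\|h_l\|_{2,2}.
$$
Sum this bound over the indices with $|j-k|+|l-k|\le A$, and sum \eqref{off} over the others. Since $A$ is arbitrary, $|B(G,H)|\le o(1)\|G\|_{X'}\|h\|_{2,2}$ as $L,N\to\infty$.

By duality this proves the lemma when $w(0)=0$. The estimate for free solutions follows by duality from
$$
\Bigl\|P_{>L}\int_0^Te^{-it\Delta}H\,dt\Bigr\|_2^2=2\Re B(P_{>L}H,H)
$$
and $\|P_{>L}H\|_{X'}\lesssim\|h\|_{2,2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{increment} for $d\ge3$]
Let $T$ be the first time at which $\|v\|_*=1$. It exists by \eqref{lwp}, and we can take $L_*:=2\eta_0^{-2}$. Since $\|v(t)\|_*^2\lesssim N^{1-4s}\|u(N^{-2}t)\|_{H^s}^2$ and $s>\frac14$, we have $t_N\to T^*$.

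Note that $s_1(d)=\frac{2+\beta}{4+3\beta}$. So we can choose $\alpha$ with
$$
\frac32\le\frac{2+\beta}{1+\beta}<\alpha<\frac{2s}{1-s}.
$$
Put $\sigma:=N^{-\alpha}$, $e_0:=N^{-s}\sigma^{s/2}$ and $e_1:=e_0+N\sigma$. The choice of $\alpha$ gives
\begin{equation}\label{num}
\sigma^{-1}e_0^2\to0,\qquad\sigma^{-1}e_1^{2+\beta}\to0,\qquad N^{\frac12}e_1\to0.
\end{equation}
Fix $\chi\in C_c^\infty(0,1)$ with $\int\chi=1$. For $0\le t\le T-\sigma$ let
$$
z(t):=\int\chi(\theta)v(t+\theta\sigma)\,d\theta,\qquad\tilde F(t):=\int\chi(\theta)F(v(t+\theta\sigma))\,d\theta.
$$
Then $iz_t+\Delta z=\tilde F$. As $L^{2d/(d+2)}\subset\dot H^{-1}$, this equation shows that $z$ is a smooth function of $t$ with values in $H^1$.

\emph{The initial time.} By the local $H^s$ theory for $u$ and the fractional chain rule (see \cite[Sections 2 and 3]{vz}), on $[0,\sigma]$ we have
$$
\||\nabla|^sv\|_{\infty,2}+\||\nabla|^sF(v)\|_{X'}\lesssim N^{-s}.
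$$
Let $K:=\sigma^{-1/2}$. On $[0,\sigma]$, $\|P_{>K}v\|_{\infty,2}\lesssim e_0$. By the equation and Bernstein's inequality, $\|P_{\le K}v_t\|_{1,2}\lesssim N^{-s}(\sigma K^{2-s}+\sigma^{1/2}K^{1-s})\lesssim e_0$. So $\|v(t)-v(0)\|_2\lesssim e_0$ for $t\le\sigma$, and $\|z_t(0)\|_2\lesssim K^2e_0$. Using $\Delta z=\tilde F-iz_t$ at frequencies above $K$, we get
\begin{equation}\label{init}
\|\nabla z(0)\|_2\lesssim K^{1-s}N^{-s}+\|P_{>K}\tilde F(0)\|_{\frac{2d}{d+2}}+K^{-1}\|z_t(0)\|_2\lesssim Ke_0\to0.
\end{equation}

\emph{Time differences.} For $0<\sigma'\le\sigma$, let $w:=v(\cdot+\sigma')-v$ on $[0,T-\sigma']$, and let
$$
\mathcal D:=\|W^{\frac12}w\|_{2,2}+\|W(\cdot+\sigma')^{\frac12}w\|_{2,2}<\infty.
$$
By \eqref{F1}, the source in the equation for $w$ has $X'$ norm $O(\mathcal D)$. Apply Lemma~\ref{weak} to $v$ and to $v(\cdot+\sigma')$. This gives
$$
\mathcal D\lesssim\eps(e_0+\mathcal D)+\|P_{\le L}w\|_X.
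$$
Since $\|v\|_X^2\lesssim1+T\lesssim N^2$, Bernstein's inequality gives
$$
\|P_{\le L}w\|_X\le\sigma\|P_{\le L}v_t\|_X\lesssim\sigma L^2\bigl(\|v\|_X+\|F(v)\|_{X'}\bigr)\lesssim\sigma L^2N.
$$
Fix $\eps$ small, and with it $L$. Then $\mathcal D\lesssim e_1$, and by the Strichartz estimate
\begin{equation}\label{diff}
\|v(\cdot+\sigma')-v\|_\cS\lesssim e_1\qquad\text{on }[0,T-\sigma'].
\end{equation}

\emph{The energy.} We have $\frac d{dt}E(z)=\Re\langle F(z)-\tilde F,z_t\rangle$. Since $\int\chi'=0$, \eqref{diff} gives $\|z_t\|_X\lesssim\sigma^{-1}e_1$. Expand $F(z(t))$ and $F(v(t+\theta\sigma))$ around $v(t)$. The constant and linear terms cancel in $F(z)-\tilde F$. By \eqref{F2}, H\"older's inequality and \eqref{diff}, $\|F(z)-\tilde F\|_{X'}\lesssim e_1^{1+\beta}$.

Let $z_N:=z(T-\sigma)$. By \eqref{num} and \eqref{init},
$$
E(z_N)\le\tfrac12\|\nabla z(0)\|_2^2+C\sigma^{-1}e_1^{2+\beta}=o(1).
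$$
By \eqref{diff}, $\|v(T)-z_N\|_2\lesssim e_1\to0$. Finally,
$$
1=\|v(T)\|_*\lesssim\|\nabla z_N\|_2^{1/2}+N^{1/2}e_1,
$$
so $\|\nabla z_N\|_2\gtrsim1$ by \eqref{num}.
\end{proof}

\section{Proof of Theorem~\ref{T1}}

We prove a more general statement.

\begin{theorem}\label{bubble}
Let $u_n$ be solutions on compact intervals $I_n$, with bounded mass and $S_{I_n}(u_n)\to\infty$. Then $(u_n)$ has a nonzero limit $v$ defined on all of $\R$, with $v\in L^\infty_tH^1_x$, $E(v)=0$ and $\cP(v)=0$, whose orbit is precompact in $L^2$ modulo scaling and translations.
\end{theorem}

\begin{proof}
Let $\cG\cK$ be the family from Proposition~\ref{family}, and let $E_0$ be as in \eqref{E0}. By Proposition~\ref{energy}, the set
$$
\cK':=\{f\in\cK\cap H^1:E_0(f)\le0\}
$$
is nonempty. We claim that it is bounded in $H^1$. For $f\in\cK'$ let $\tilde f:=e^{-ix\cdot\cP(f)/m}f$. By the Gagliardo--Nirenberg inequality, for every $\lambda>0$,
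$$
\|\nabla\tilde f\|_2^2\lesssim\|f\|_q^q\lesssim\lambda^pm+\|(|f|-\lambda)_+\|_2^p\,\|\nabla\tilde f\|_2^2.
$$
As $\cK$ is compact, the last term can be absorbed for a fixed large $\lambda$. So $\|\nabla\tilde f\|_2\lesssim1$. The Fourier transforms of $f$ and $\tilde f$ then both have most of their mass in a fixed ball. Hence $|\cP(f)|\lesssim1$, which proves the claim.

On bounded subsets of $H^1$, both $\cP$ and the $L^q$ norm are continuous for the $L^2$ topology, and $E_0$ is lower semicontinuous. So $\cK'$ is compact in $L^2\cap L^q$. The condition $E_0\le0$ is preserved by $\cG$ and by the flow. Thus $\cG\cK'$ is a compact family.

Let $v$ be the solution in this family given by Lemma~\ref{global}, boosted so that $\cP(v)=0$. Then $E(v)\le0$, and the claim gives
$$
|\xi(t)|+\|\nabla v(t)\|_2\lesssim N(t)\le1,\qquad\|v(t)\|_q^q\lesssim N(t)^2.
$$
This yields the $H^1$ bound and the stated precompactness.

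Suppose that $E(v)<0$. Then $\|v(t)\|_q\gtrsim1$, so $N(t)\sim1$. The orbit is therefore precompact in $L^2\cap L^q$ modulo translations. Use \eqref{mor} with $z=v$, $\mathrm{Err}=0$ and $R$ constant; the identity holds for $H^1$ solutions by the usual approximation. We have $R\nabla^2a\le1$, and $R\Delta a\to d$ boundedly and locally uniformly as $R\to\infty$. So by \eqref{E0},
$$
R\cM'(t)\le4mE(v)+o(1)\qquad\text{as }R\to\infty,
$$
uniformly in $t\in\R$. This is impossible, since $\cM$ is bounded. Hence $E(v)=0$.
\end{proof}

To deduce Theorem~\ref{T1}, choose $I_n=[a_n,b_n]\subset[0,T^*)$ with $a_n\to T^*$ and $S_{I_n}(u)\to\infty$. Let $\tilde u_n$ be copies of $u|_{I_n}$, of scale $\rho_n$, that converge to the solution $v$ of Theorem~\ref{bubble}. Along a subsequence, $\tilde u_n(t)\to v(t)$ in $L^2_{loc}(\R^d)$ for almost every $t$. Fix one such $t$. Since the mass is bounded, the convergence also holds weakly in $L^2$.

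Now $\tilde u_n(t)=g_nu(t_n)$ with $t_n\in I_n$ and $g_n\in\cG$. The time intervals of the $\tilde u_n$ exhaust $\R$, so $\rho_n^{-2}(T^*-t_n)\to\infty$. Pass to a subsequence along which $t_n$ increases and the phases of the $g_n$ converge. Then \eqref{conv} holds with $V=e^{i\theta}v(t)$ for some $\theta$. Finally, $\|V\|_2\ge\|Q\|_2$ by \eqref{gn}. \qed

\section{Proof of Theorem~\ref{T2}}

Let $t_N$ and $z_N$ be as in Proposition~\ref{increment}. We claim that $\limsup_{N\to\infty}N^2(T^*-t_N)=\infty$. Suppose instead that $N^2(T^*-t_N)<C$ for all large $N$. Given $t$ close to $T^*$, take $N^2=C/(T^*-t)$. Then $t<t_N$, so $\|P_{>L_*N}u(t)\|_2\le\eta_0$. By Bernstein's inequality, the $L^2$ norm of $u(t)$ on any cube of side $2\eps(T^*-t)^{1/2}$ is at most $\eta_0+O(\eps^{d/2})$. For small $\eps$ this contradicts Theorem~\ref{KK}.

Choose $N_n\to\infty$ such that $t_n:=t_{N_n}$ increases and $N_n^2(T^*-t_n)\to\infty$. Let
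$$
\lambda_n:=\|\nabla z_{N_n}\|_2^{-1}\lesssim1,\qquad f_n:=\lambda_n^{\frac d2}z_{N_n}(\lambda_n\cdot),\qquad\rho_n:=\lambda_n/N_n.
$$
Then $\rho_n=o((T^*-t_n)^{1/2})$, $\|\nabla f_n\|_2=1$ and $\limsup E(f_n)\le0$. Moreover,
$$
\|\rho_n^{\frac d2}u(t_n,\rho_n\cdot)-f_n\|_2\to0.
$$
The theorem now follows from Lemma~\ref{HK} and Rellich's theorem. \qed

\section{Proof of Theorem~\ref{T3}}

Apply Lemma~\ref{bad} to $u(t_n+\cdot)$, with $b_n<T^*-t_n$ chosen so that $S_{[t_n,t_n+b_n]}(u)\to\infty$. We obtain $g_n$, $s_n$ and $\phi\ne0$, with $\rho_n\lesssim(T^*-t_n)^{1/2}$. We claim that $s_n\equiv0$.

Suppose that $s_n\to-\infty$. Let $\tilde u_n$ be the copy of $u$ with $\tilde u_n(s_n)=g_nu(t_n)$. The initial time of $u$ corresponds to $s_n':=s_n-\rho_n^{-2}t_n$. Since $d\ge4$, we have $\frac{2d}{d+4}\ge1$, and $\|F(\tilde u_n)\|_{2d/(d+4)}=\|u_0\|_2^{1+p}$. For a Schwartz function $f$, Duhamel's formula and the dispersive estimate give
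$$
|\langle\tilde u_n(s_n),e^{is_n\Delta}f\rangle|\le|\langle\tilde u_n(s_n'),e^{is_n'\Delta}f\rangle|+C_f\int_{-\infty}^{s_n}|t|^{-2}\,dt.
$$
The left side tends to $|\langle\phi,f\rangle|$, and the integral tends to zero. For the remaining term, write $u_0$ as a function in $L^1\cap L^2$ plus a function of $L^2$ norm at most $\eps$. Then this term is at most
$$
C_{\eps,f}\,\rho_n^{-\frac d2}|s_n'|^{-\frac d2}+\eps\|f\|_2\le C'_{\eps,f}\,\rho_n^{\frac d2}+\eps\|f\|_2.
$$
As $\rho_n\to0$ and $\eps$ is arbitrary, $\langle\phi,f\rangle=0$ for all $f$. This contradicts $\phi\ne0$.

Thus $g_nu(t_n)\rightharpoonup\phi$, and the solution with datum $\phi$ does not scatter forward. By Dodson's theorem \cite{dod-foc}, all solutions of mass less than $M(Q)$ scatter. So $\|\phi\|_2\ge\|Q\|_2$. After passing to a subsequence along which the phases converge, we obtain the first assertion.

For the second, note that $\alpha(t_n)/\rho_n\to\infty$. By weak lower semicontinuity of the $L^2$ norm on balls,
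$$
\liminf_{n\to\infty}\int_{|x-x_n|\le\alpha(t_n)}|u(t_n,x)|^2\,dx\ge M(\phi)\ge M(Q)
$$
along our subsequence. Since the original sequence $t_n$ was arbitrary, the theorem follows. \qed

\begin{thebibliography}{99}

\bibitem{bv} P.~B\'egout, A.~Vargas, \emph{Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation}, Trans. Amer. Math. Soc. \textbf{359} (2007), 5257--5282.

\bibitem{bou} J.~Bourgain, \emph{Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity}, Int. Math. Res. Not. (1998), 253--283.

\bibitem{caz} T.~Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes \textbf{10}, Amer. Math. Soc., 2003.

\bibitem{cr} J.~Colliander, P.~Rapha\"el, \emph{Rough blowup solutions to the $L^2$ critical NLS}, Math. Ann. \textbf{345} (2009), 307--366.

\bibitem{crsw} J.~Colliander, S.~Raynor, C.~Sulem, J.~D.~Wright, \emph{Ground state mass concentration in the $L^2$-critical nonlinear Schr\"odinger equation below $H^1$}, Math. Res. Lett. \textbf{12} (2005), 357--375.

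\bibitem{cet} P.~Constantin, W.~E, E.~Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. \textbf{165} (1994), 207--209.

\bibitem{dod-def} B.~Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation}: $d\ge3$, J. Amer. Math. Soc. \textbf{25} (2012), 429--463; $d=1$, Amer. J. Math. \textbf{138} (2016), 531--569; $d=2$, Duke Math. J. \textbf{165} (2016), 3435--3516.

\bibitem{dod-foc} B.~Dodson, \emph{Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state}, Adv. Math. \textbf{285} (2015), 1589--1618.

\bibitem{dod-seq} B.~Dodson, \emph{The $L^2$ sequential convergence of a solution to the mass-critical NLS above the ground state}, arXiv:2101.09172; for $d=1$, arXiv:2011.02569.

\bibitem{dkm} T.~Duyckaerts, C.~Kenig, F.~Merle, \emph{Profiles for bounded solutions of dispersive equations, with applications to energy-critical wave and Schr\"odinger equations}, Commun. Pure Appl. Anal. \textbf{14} (2015), 1275--1326.

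\bibitem{fan} C.~Fan, \emph{The $L^2$ weak sequential convergence of radial mass critical NLS solutions with mass above the ground state}, arXiv:1607.04194.

\bibitem{hk1} T.~Hmidi, S.~Keraani, \emph{Blowup theory for the critical nonlinear Schr\"odinger equations revisited}, Int. Math. Res. Not. (2005), 2815--2828.

\bibitem{hk2} T.~Hmidi, S.~Keraani, \emph{Remarks on the blowup for the $L^2$-critical nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. \textbf{38} (2006), 1035--1047.

\bibitem{kato} T.~Kato, \emph{On nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{46} (1987), 113--129.

\bibitem{kt} M.~Keel, T.~Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998), 955--980.

\bibitem{ker} S.~Keraani, \emph{On the blow up phenomenon of the critical nonlinear Schr\"odinger equation}, J. Funct. Anal. \textbf{235} (2006), 171--192.

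\bibitem{ktv} R.~Killip, T.~Tao, M.~Visan, \emph{The cubic nonlinear Schr\"odinger equation in two dimensions with radial data}, J. Eur. Math. Soc. \textbf{11} (2009), 1203--1258.

\bibitem{kv} R.~Killip, M.~Visan, \emph{Nonlinear Schr\"odinger equations at critical regularity}, Clay Math. Proc. \textbf{17} (2013), 325--437.

\bibitem{kvz} R.~Killip, M.~Visan, X.~Zhang, \emph{The mass-critical nonlinear Schr\"odinger equation with radial data in dimensions three and higher}, Anal. PDE \textbf{1} (2008), 229--266.

\bibitem{kk} B.~Kwak, S.~Kwon, \emph{A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schr\"odinger equation}, arXiv:2602.21968.

\bibitem{mmsz} Z.~Ma, C.~Miao, Y.~Song, J.~Zheng, \emph{Rough log-log blowup solutions to mass-critical NLS in higher dimensions $d\ge3$}, arXiv:2609.29818.

\bibitem{mr} F.~Merle, P.~Rapha\"el, \emph{Profiles and quantization of the blow up mass for critical nonlinear Schr\"odinger equation}, Comm. Math. Phys. \textbf{253} (2005), 675--704.

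\bibitem{mt} F.~Merle, Y.~Tsutsumi, \emph{$L^2$ concentration of blow-up solutions for the nonlinear Schr\"odinger equation with critical power nonlinearity}, J. Differential Equations \textbf{84} (1990), 205--214.

\bibitem{nawa} H.~Nawa, \emph{Asymptotic and limiting profiles of blowup solutions of the nonlinear Schr\"odinger equation with critical power}, Comm. Pure Appl. Math. \textbf{52} (1999), 193--270.

\bibitem{tao} T.~Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. \textbf{4} (2007), 1--53.

\bibitem{tvz} T.~Tao, M.~Visan, X.~Zhang, \emph{Minimal-mass blowup solutions of the mass-critical NLS}, Forum Math. \textbf{20} (2008), 881--919.

\bibitem{tz} N.~Tzirakis, \emph{Mass concentration phenomenon for the quintic nonlinear Schr\"odinger equation in one dimension}, SIAM J. Math. Anal. \textbf{37} (2006), 1923--1946.

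\bibitem{vz} M.~Visan, X.~Zhang, \emph{On the blowup for the $L^2$-critical focusing nonlinear Schr\"odinger equation in higher dimensions below the energy class}, SIAM J. Math. Anal. \textbf{39} (2007), 34--56.

\bibitem{wein} M.~I.~Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. \textbf{87} (1983), 567--576.

\bibitem{invsq} \emph{Global well-posedness and scattering for the mass-critical NLS with an inverse-square potential}, preprint, arXiv:2612.07336.

\end{thebibliography}

\end{document}
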